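\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\bdy}{\partial}
\newcommand{\PP}{\mathcal P}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Embed}{\textsc{Embed}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Embeddability in $\mathbb R^3$ is NP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that deciding whether a finite simplicial complex embeds in $\mathbb R^3$ is in NP, and is therefore NP-complete.
\end{abstract}
\maketitle

\section{Introduction}

In this paper 3-manifolds are compact and orientable, embeddings are piecewise linear, and a triangulation of a manifold may identify faces of a single tetrahedron. Let $\Embed_{k\to3}$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ embeds in $\mathbb R^3$. For $k=2$ this is the three-dimensional analogue of testing a graph for planarity. We determine its complexity:

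\begin{thm}
\label{t:main}
The problems $\Embed_{2\to3}$ and $\Embed_{3\to3}$, and the problem of deciding whether a triangulated 3-manifold embeds in $S^3$, are NP-complete. In particular, inputs of size $n$ can be decided in time $2^{\poly(n)}$.
\end{thm}

For closed manifolds, membership in NP is due to Ivanov \cite{Iv} and Schleimer \cite{Sc}. Jaco and Sedgwick \cite{JS} gave an algorithm when the boundary is one torus. Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW} proved decidability in general, using planar surfaces found by Li \cite{Li} and the theorem of Bachman, Derby-Talbot and Sedgwick \cite{BDTS} that such surfaces can be made almost normal. Their bound on the running time exceeds a tower of exponentials, and they asked whether the problem is in NP. NP-hardness was proved by de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST}. Our contribution is membership in NP, which rests on the following:

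\begin{thm}
\label{t:small}
There is a polynomial $p$ such that the following hold for every 3-manifold $X$ that has a triangulation with $t$ tetrahedra and embeds in $S^3$.
\begin{enumerate}
\item The triangulation extends to one with at most $p(t)$ tetrahedra of a manifold that embeds in $S^3$ and whose boundary is a union of tori.
\item If $\bdy X$ is a union of tori, then $S^3$ is a Dehn filling of $X$ along slopes that meet the edges at most $2^{p(t)}$ times.
\end{enumerate}
\end{thm}

The algorithm of \cite{MSTW} finds a short meridian, attaches a 2-handle along it, and repeats. Each repetition enlarges the triangulation, and this is the source of the tower. We instead keep track of hyperbolic volume, and rebuild the triangulation from the geometry after every step. For this to work, the meridian must be short in the hyperbolic metric, with a bound that depends only on the genus of the boundary. Such estimates are known for essential surfaces \cite{Ag, La1, La2}, but Li's surfaces may be only strongly irreducible. We treat them by straightening a normal surface in the canonical polyhedral decomposition, in the manner of Tutte's barycentric embeddings \cite{Tu}.

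Section 2 defines blocks and estimates changes of volume. Section 3 adapts the disk complex argument of \cite{BDTS} to truncated polyhedra, and Section 4 uses it to find a short meridian. Section 5 compares a triangulation with the geometry, and Section 6 carries out the induction that proves Theorem \ref{t:small}. Section 7 turns that theorem into a certificate.

\section{Blocks and Volume}

We write $\poly(\cdot)$ for a quantity bounded by a universal polynomial, and $c$ and $C$ for small and large universal constants. The {\it length} of a curve in a triangulated surface is the least number of points in which an isotopic curve meets the edges.

For a 3-manifold $M$, let $\Sigma(M)$ be the union of the boundary components of genus at least two, and put
\[\gamma(M)=-\chi(\Sigma(M)),\qquad V(M)=\tfrac12 v_3\|DM\|.\]
Here $DM$ is the double, $\|\cdot\|$ is simplicial volume, and $v_3$ is the volume of the regular ideal tetrahedron. The quantity $V(M)$ is at most linear in the number of tetrahedra. It is unchanged by cutting along spheres and disks, and subadditive under gluing along tori. If $M$ is irreducible and $\bdy$-irreducible, it is the total volume of the hyperbolic pieces of the JSJ decomposition along tori and annuli.

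\begin{dfn}
A {\it block} is a connected 3-manifold $B$ together with a union $A$ of disjoint annuli, with boundary in $\Sigma=\Sigma(B)$, that cuts $B$ into pieces of three kinds.
\begin{enumerate}
\item A {\it hyperbolic piece} $G$ has, after deleting its boundary tori and the annuli of $A$, a finite volume hyperbolic metric with geodesic boundary $\Sigma\cap G$.
\item A {\it window} is an $I$-bundle over a surface of negative Euler characteristic, with vertical boundary in $A$ and horizontal boundary in $\Sigma$.
\item A {\it binding} is a product $T^2\times I$. One end is a component of $\bdy B$. The other consists of $k\ge1$ parallel essential annuli of $A$, alternating with $k$ annuli in $\Sigma$. Their slope is the {\it fiber}.
\end{enumerate}
We require that each annulus of $A$ have a binding on exactly one side. Let $a(B)$ be the number of annuli in which $\Sigma$ meets the bindings, so that $a(B)\le\frac32\gamma(B)$.
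\end{dfn}

For a hyperbolic piece $G$, let $\widehat G$ be its double along $\Sigma\cap G$, or $G$ itself if this surface is empty. Fix a Margulis constant small enough that distinct cusps and tubes are far apart. By symmetry, the toral cusps of $G$ miss $\Sigma$. We measure slopes on their boundaries. The {\it thick length} of a path in $\Sigma\cap G$ is the length of the part outside the cusps. A closed geodesic is {\it short} if its length is less than a universal constant, chosen so that its tube has radius at least $10$.

\begin{lem}
\label{l:w}
Put $w=c/(\gamma(B)+1)$. Two boundary planes of the universal cover of $G$ are either tangent at infinity or at distance at least $w$. A short geodesic of $\widehat G$ whose tube meets $\Sigma$ has length at least $c\min(w,1/V(B))$.
\end{lem}

\begin{proof}
If the planes are at distance $d>0$, then one projects orthogonally to a disk of area $2\pi(\coth d-1)$ in the other, and this disk embeds in $\Sigma$ \cite{Ba}. This gives the first claim. A tube meeting $\Sigma$ is invariant under the reflection. So its core is either orthogonal to $\Sigma$, and has length at least $2w$, or lies in $\Sigma$. In the second case the core has no rotational part, so if it has length $\ell$ then the tube has volume at least $c/\ell$.
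\end{proof}

\begin{dfn}
A pants decomposition of $\Sigma$ is {\it adapted} if it contains the core of each annulus in which $\Sigma$ meets a binding, and in each window is the preimage of a pants decomposition of the base (one-sided curves are allowed). It is {\it geometric} if, in addition, its other curves are geodesics of length $O(\gamma(B))$ and include all short geodesics in $\Sigma$.
\end{dfn}

By Bers' theorem, any choice in the windows extends to a geometric pants decomposition. We will use the theorem of Lackenby and Yazdi \cite{LY} that two pants decompositions of a surface $\Sigma$ that meet in $I$ points are related by $\poly(|\chi(\Sigma)|,\log(I+2))$ elementary moves.

\begin{lem}
\label{l:volume}
Let $B^\circ$ be obtained from $B$ by drilling out short geodesics of total length $\ell$ whose tubes miss $\Sigma$.
\begin{enumerate}
\item $V(B^\circ)\le V(B)+C\ell$.
\item Filling a toral cusp along a slope $s$ of length at most $K$, where $K\ge1$, gives $V(B^\circ(s))\le V(B)+C\ell-c/K^2$.
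\item Attaching a 2-handle along a curve $\alpha\subset\Sigma$ that meets a geometric pants decomposition $\PP$ in $I$ points gives
\[V(B^\circ[\alpha])\le V(B)+C\ell+\poly(\gamma(B),\log(I+2)).\]
\end{enumerate}
Moreover, a non-hyperbolic filling of one cusp of a hyperbolic manifold lowers simplicial volume by at least $c$.
\end{lem}

\begin{proof}
We follow the method of \cite{AST}. By Perelman's work, a closed 3-manifold $M$ with scalar curvature $R\ge-6$ has volume at least $v_3\|M\|$ \cite[\S93]{KL}. The Yamabe constant of any metric is at least $-\|R_-\|_{3/2}$ by H\"older's inequality, where $R_-$ is the negative part of $R$. Hence every metric satisfies
\begin{equation}
\label{e:perelman}
v_3\|M\|\le\int_M(R_-/6)^{3/2}.
\end{equation}
By doubling, this also holds when $\bdy M$ consists of tori near which the metric is a product. We apply it to modifications of the manifolds $\widehat G$. Cusps can be truncated far out, at arbitrarily small cost.

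For (1), delete the tube of radius $1$ about each geodesic, and change the metric between radii $1$ and $2$ to be a product near the boundary. This uses bounded curvature on a region of volume $O(\ell)$.

For (2), let the cusp torus have area $a\ge c$. Replace the cusp, which has volume $a/2$, by a hyperbolic tube with the same boundary and with meridian $s$. Its radius $r_0$ satisfies $2\pi\sinh r_0\le K$, and its volume is $(a/2)\tanh r_0$. Near the junction the metric has the form $dr^2+e^{2u}dx^2+e^{2v}dy^2$, and
\[R=-2\big((u+v)''+u'^2+u'v'+v'^2\big).\]
At the junction $(u+v)'$ drops from $\coth r_0+\tanh r_0$ to $2$. So we can smooth $u$ and $v$ in an arbitrarily thin shell, keeping $R$ bounded below. The right side of \eqref{e:perelman} decreases by nearly $(a/2)(1-\tanh r_0)\ge c/K^2$. The last claim of the lemma follows, since a non-hyperbolic filling slope has length at most $2\pi$.

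For (3), we first bound $\|DB^\circ-\PP\|$. Windows and bindings contribute graph manifolds. The short curves of $\PP$ are drilled as in (1). The others lie in the thick part of $\Sigma$. Space them evenly in a bounded geometry triangulation of that part. By Lemma \ref{l:w} they then have embedded tubes in $\widehat G$ of radius $r=1/\poly(\gamma)$, with total length $\poly(\gamma)$ and curvature $O(1/r)$. Drilling them uses scalar curvature $O(r^{-2})$ inside these tubes, and so adds $\poly(\gamma)$ to \eqref{e:perelman}.

An elementary move on $\PP$ increases $\|DB^\circ-\PP\|$ by at most a constant. Indeed, the new manifold is a Dehn filling of the one obtained by cutting along the pants involved and inserting two standard octahedral pieces \cite{Ag2}, and volume is additive along thrice-punctured spheres \cite{Ad}. Successive surgeries extend $\alpha$ to a pants decomposition $\PP'$ meeting $\PP$ in $2^{O(\gamma)}(I+1)$ points. Now apply \cite{LY}, and note that the double of $B^\circ[\alpha]$ is a Dehn filling of $DB^\circ-\PP'$.
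\end{proof}

\section{The skeleton: strongly irreducible implies normal away from one point}

A separating surface is {\it strongly irreducible} if it has compressing disks on both sides, and any two on opposite sides meet. It is {\it $\bdy$-strongly irreducible} if the same is true when $\bdy$-compressing disks are also allowed. It is {\it essential} if it is incompressible and $\bdy$-incompressible, and is not a sphere or disk; we use this last term for non-separating surfaces too.

\begin{dfn}
Let $Z$ be irreducible and $\bdy$-irreducible. A {\it skeleton} in $Z$ consists of disjoint properly embedded arcs, the {\it edges}, and polygons with disjoint embedded interiors, the {\it faces}. Each face has at least four sides, which alternately run along an edge and lie in $\bdy Z$. Each edge is a side of some face. In the universal cover, distinct sides of a face must lie on distinct edges or distinct boundary components. An arc in a face is {\it bad} if it joins a side to itself or to an adjacent side.
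\end{dfn}

\begin{pro}
\label{p:normal}
Let $P\subset Z$ be a connected surface with non-empty essential boundary that is either essential, or both strongly irreducible and $\bdy$-strongly irreducible. Then $P$ can be isotoped to meet the faces only in arcs, so that the bad arcs, if any, all cut off a corner and end at the same point $p_0$ of an edge.
\end{pro}

We need some terminology for the proof. A {\it puncture} is a point of $P$ on an edge. A {\it state} is a cooriented surface isotopic to $P$ and transverse to the edges, considered up to isotopy through such surfaces. Let $Z^\circ$ be the exterior of the edges, and $P^\circ=P\cap Z^\circ$.

\begin{dfn}
A {\it reducing disk} is (1) a compressing disk for $P^\circ$, or a $\bdy$-compressing disk for $P^\circ$ whose arc on $\bdy Z^\circ$
\begin{enumerate}
\item[(2)] lies in $\bdy Z$,
\item[(3)] runs along an edge from one puncture to the next, or
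\item[(4)] runs in $\bdy Z$ to the end of an edge, and then along the edge to the first puncture.
\end{enumerate}
Its {\it curve} is its intersection with $P^\circ$. It is {\it honest} if it has type (1) or (2) and its curve is essential in $P$. Two disks of type (4) are {\it opposed} if they use opposite ends of an edge that has only one puncture.
\end{dfn}

A reducing disk $D$ that is not honest determines a state $P/D$ with fewer punctures. For types (3) and (4), push $P$ across $D$. For types (1) and (2), surger along $D$ and discard the resulting sphere or disk.

\begin{lem}
\label{l:labels}
Suppose $P$ is strongly irreducible and $\bdy$-strongly irreducible. Then some state either has no reducing disks, or has a labeling of its reducing disks by $+$ and $-$ such that both labels occur, and disks with disjoint curves have the same label unless they are opposed.
\end{lem}

\begin{proof}
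We argue by induction. Suppose that each state with fewer than $n$ punctures has reducing disks, all with the same label, which we call the label of the state. For a state with $n$ punctures, label an honest disk by the side of $P$ on which it lies. Give any other reducing disk $D$ the label of $P/D$.

We claim that disjoint disks $D$ and $E$ that are not opposed have the same label. If both are honest, this is $\bdy$-strong irreducibility. If only $D$ is honest, then it is also an honest disk for $P/E$. Suppose neither is honest. If they share no puncture, then the two moves commute or one is absorbed by the other. So $P/D$ and $P/E$ lead to a common state, by at most one further move each. There are three ways to share a puncture.
\begin{itemize}
\item Both disks have type (3), and they share just one puncture. Then $P/D=P/E$.
\item $D$ has type (3) and $E$ has type (4). Then $D$ becomes a disk of type (4) for $P/E$, and $(P/E)/D=P/D$.
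\item They run along the same segment of an edge, and so lie on the same side of $P$. Then $E$ becomes a disk of type (1) or (2), possibly trivial, for $P/D$, as does $D$ for $P/E$. The two surgeries give the same surface. So either both of these disks are honest, or they lead to the same state.
\end{itemize}
This proves the claim. If only the curves of $D$ and $E$ are disjoint, remove their other intersections by surgery along innermost circles and outermost arcs. Each surgery replaces $D$ by a disjoint reducing disk of the same type with a parallel curve, so it preserves the label.

Thus either we reach a state as in the lemma, or every state receives a label. In the second case all states have the same label, because a generic isotopy changes the state only by moves of types (3) and (4) and their inverses. But a compressing disk on either side of $P$ can be shrunk, by an isotopy of $P$, until it misses the edges. So both labels occur, a contradiction.
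\end{proof}

\begin{proof}[Proof of Proposition \ref{p:normal}]
The faces meet $Z^\circ$ in a union $\Phi$ of disjoint disks. Call a component of $P^\circ\cap\Phi$ {\it trivial} if it is inessential in $P^\circ$. By the condition on universal covers, a trivial arc joins a side in $\bdy Z$ to itself, and no edge lies in a boundary-parallel ball. So trivial components can be removed without changing the state or creating intersections.

Call a non-trivial circle or non-trivial bad arc {\it offending}. An offending component that is innermost among those in its face is the curve of a reducing disk: take the subdisk of the face that it cuts off, and surger away trivial intersections. We are done if some position has no offending component. This is so whenever the state has no reducing disks. In particular, for essential $P$ we may use any state with fewest punctures.

Otherwise take the labeled state of Lemma \ref{l:labels}, and disks $D_+$ and $D_-$ with different labels. Shrinking $D_\pm$ gives a position in which it misses $\Phi$. Join these two positions by a generic isotopy within the state, and choose an innermost offending component between each pair of consecutive tangencies. The intersections with $\Phi$ just before and just after a tangency are disjoint in $P^\circ$, being nearby level sets of a function. So we obtain a sequence of reducing disks from $D_+$ to $D_-$ in which consecutive disks have disjoint curves.

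Two consecutive disks $D$ and $E$ must then be opposed and have different labels. Let $p_0$ be their puncture. They lie on opposite sides of $P$, so they are disjoint, and we can shrink both into a neighborhood of their edge, away from $\Phi$. In this position the disk given by any innermost offending component must be opposed to $D$ or to $E$. So that component cuts off a corner and ends at $p_0$. No bad arc can enclose it, since $p_0$ is the only puncture on its edge.
\end{proof}

\section{The meridian: normal implies short}

Let $B\subset S^3$ be a block such that each component of $\Sigma$ bounds a handlebody in the complement. Each torus of $\bdy B$ bounds either a solid torus or a non-trivial knot exterior in the complement. A {\it meridian} is an essential curve in $\bdy B$ that bounds a disk in the complement.

\begin{dfn}
Suppose a binding with $k$ annuli faces a solid torus, whose meridian meets the fiber $q$ times. The binding is {\it removable} if $kq\le1$, or if $kq=2$ and each of its annuli borders a window.
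\end{dfn}

\begin{pro}
\label{p:short}
For some $K=\poly(\gamma(B))$, one of the following holds.
\begin{enumerate}
\item[(a)] Some binding is removable.
\item[(b)] Some toral cusp of a hyperbolic piece has a meridian of length at most $K$.
\item[(c)] There is a meridian $\alpha\subset\Sigma$, and in the base of each window a system of arcs cutting it into a disk, with the following properties. In minimal position $\alpha$ meets $\bdy A$ at most $K$ times. Its parts in the windows can be isotoped to meet the preimages of these arcs at most $K$ times. The geodesic representatives of its parts in the hyperbolic pieces have total thick length at most $K$.
\end{enumerate}
\end{pro}

If $B$ is a single window with closed base, then it is a product. We then take any meridian $\alpha$ in (c), and use $\alpha$ itself in place of the arcs. For the rest of the section we exclude this case, and assume that no binding is removable.

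Let $Z$ be the union of $B$ and the complementary solid tori that face bindings. A filled binding with $k=2$ and $q=1$ is a product between its two annuli, and we collapse it to one annulus. Call the hyperbolic pieces, the unfilled bindings, and the filled bindings with $kq\ge3$ {\it rigid}. Every annulus borders a rigid piece, and every neighbor of a window is rigid. The annuli are incompressible and $\bdy$-incompressible in each piece, so $Z$ is irreducible and $\bdy$-irreducible.

\begin{lem}
\label{l:planar}
There is a planar surface $P\subset Z$ as in Proposition \ref{p:normal}, with $m\ge2$ boundary components, all but at most one of which are meridians.
\end{lem}

\begin{proof}
If the complement of $Z$ consists of handlebodies, this is Li's theorem \cite{Li}, in the form used in \cite{MSTW}: there is a planar surface that is either essential with at most one non-meridian boundary component, or strongly irreducible and $\bdy$-strongly irreducible with only meridians as boundary.

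Otherwise, the union of $Z$ and the complementary handlebodies has compressible boundary, since $S^3$ contains no incompressible torus. A compressing disk yields a planar surface in $Z$ with exactly one boundary component that is not null-homotopic in the complement of $Z$, the others being meridians. Choose such a surface $P$ with fewest boundary components. It is not a disk. A compression or $\bdy$-compression of $P$, followed by capping off trivial boundary curves, would give such a surface with fewer boundary components. The only case needing comment is a $\bdy$-compression that splits a meridian into two curves. These cobound an annulus in the complement. If they are null-homotopic there, keep the component containing the old exceptional curve, and otherwise keep the other component. So $P$ is essential.
\end{proof}

We now construct a skeleton. Let $G$ be a hyperbolic piece, with universal cover $\widetilde G$ in the hyperboloid model. The {\it sites} of $G$ are the outward unit normals to the boundary planes of $\widetilde G$, and the null vectors $v$ for which $\{-\ip xv\le1\}$ is a lift of a toral cusp. Distinct sites satisfy $\ip v{v'}\le-1$.

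The convex hull construction of Epstein--Penner \cite{EP} and Kojima \cite{Ko} (see \cite{FP} for annular cusps) cuts $G$ into finitely many convex cells. They come from the normal fan of the polyhedron $\{y:-\ip yv\ge1\text{ for all sites }v\}$. Each cell lifts to the intersection of $\widetilde G$ with the cone on finitely many sites, its {\it vertices}. It has a {\it center} $z\in\mathbb H^3$, for which $-\ip zv$ attains its minimum over all sites exactly at the vertices. An edge of a cell is the common perpendicular of two sites. For two tangent planes it {\it degenerates} to their ideal point, and becomes a spanning arc of $A$ when the cusps are truncated.

Our skeleton consists of the edges and faces of these cells, vertical rectangles that cut each window into hexagonal prisms, and the rectangles into which all of these cut $A$. We keep the edges coming from the two sides of an annulus distinct. Put $P$ in the position given by Proposition \ref{p:normal}.

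Cut $P$ along $A$ and the rectangles in the windows, and call the components {\it patches}. For a surface $S$ with corners put $\iota(S)=-\chi(S)+\frac14\#\{\text{corners}\}$. The values of $\iota$ on the patches sum to $m-2$. A {\it square} is a patch that is a disk with four corners and does not contain $p_0$ in its boundary.

\begin{lem}
\label{l:count}
The patches that are not squares have $O(m)$ corners in all, and the sum of $|\iota|$ over all patches is $O(m)$. A square in a prism is vertical. A square in a rigid piece meets $\Sigma$ in two arcs that are inessential in that piece's part of $\Sigma$.
\end{lem}

\begin{proof}
At most four patches have $p_0$ in their boundary, and each has $\iota\ge-1$. Elsewhere, the arcs of $P$ in all rectangles are vertical or horizontal. So each boundary curve of any other patch in a prism is either horizontal, with six corners, or contains a positive even number of vertical arcs. In the other pieces, a disk with fewer than four corners would compress $\bdy Z$ or $A$, or $\bdy$-compress $A$. So all these patches have $\iota\ge0$, and those that are not squares have at most $12\iota$ corners.

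A square in a hyperbolic piece with an essential arc would double to an essential annulus. In a binding, the boundary of such a square would be an essential curve crossing the annuli twice, which forces the binding to be filled with $kq=2$.
\end{proof}

The next three lemmas bound the length of $\bdy P$ in a hyperbolic piece $G$.

\begin{lem}
\label{l:cells}
\begin{enumerate}
\item If $x\in\widetilde G$ lies in the cone on some of the vertices of a cell, and $v$ is a site not among these, then $-\ip xv\ge\frac12$.
\item Each vertex $v$ of a cell cuts out a polygon on its plane or horosphere. Any two points on the sides of this polygon are joined in it by a path of thick length $O(1/w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x=\sum a_iv_i$ and $t=-\ip xv$, so that $t\ge\sum a_i$. Let $z$ be the center, $h=-\ip z{v_i}$, and $d=d(x,z)$. Then $\cosh d=h\sum a_i\le ht$, while
\[h\le-\ip zv\le\big(t+\sqrt{1+t^2}\big)\cosh d.\]
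Hence $t(t+\sqrt{1+t^2})\ge1$, which gives (1).

For (2), it is enough to consider the segment between the feet of two other vertices $v'$ and $v''$. Suppose $v$ is spacelike. The segment is a side of the truncated triangle spanned by $v,v',v''$, which has area $\pi$. Above each point of the segment outside the cusps, the perpendicular stays in this triangle for a distance at least $cw$. This follows from (1) and Lemma \ref{l:w}, together with the fact that tangent planes are a definite distance apart outside the cusps. So the segment has thick length $O(1/w)$. If $v$ is null, the triangle contains the whole sector of the horoball $\{-\ip xv\le\frac12\}$ between its two sides, and the same argument applies.
\end{proof}

We will {\it straighten} $P\cap G$ as follows. Each puncture on a non-degenerate edge is given a position on that edge, and each puncture on a degenerate edge is placed at the ideal point. If $p_0$ is on a non-degenerate edge, it is placed at distance at least $cw$ from the planes at its ends, and outside the horoballs $\{-\ip xv<\frac12\}$. An arc in a face between two punctures becomes a geodesic. An arc with an end on the side belonging to a site $v$ becomes the geodesic perpendicular to the plane of $v$, or asymptotic to $v$ if $v$ is null. In particular, an arc between two tangent planes collapses to their ideal point.

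\begin{lem}
\label{l:saddle}
The positions can be chosen so that, at each puncture other than $p_0$ on a non-degenerate edge, the angles between consecutive arcs sum to at least $2\pi$.
\end{lem}

\begin{proof}
We work equivariantly in $\widetilde G$. Let $p$ be such a puncture, on the edge $e$ joining sites $v$ and $v'$. Each face $f$ at $e$ contains one arc at $p$. Let $q_f$ be a vector representing the position of its other end if that is a puncture, and the corresponding site otherwise. The arc is not bad, so $q_f$ is not in the span of $v$ and $v'$.

The faces surround $e$ with dihedral angles less than $\pi$. So they determine rays in $\mathbb R^{3,1}/\operatorname{span}(v,v')$ that contain non-zero vectors $n_f$ with $\sum n_f=0$. Fix these, scale $q_f$ to project to $n_f$, and put $u=\sum q_f$. Then $u\in\operatorname{span}(v,v')$. The numbers $\ip uv$ and $\ip u{v'}$ are non-positive and not both zero, so $u$ represents a point of $e$.

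If $p$ is placed at this point, then the projections of the $q_f$ to the tangent space at $p$ sum to zero. They point along the straightened arcs. A closed spherical curve that does not lie in an open hemisphere has length at least $2\pi$. So it suffices to find a fixed point of the map that sends every $p$ to its $u$.

Truncate the edges far out in the toral cusps, and compose this map with the retraction to the truncated edges. Brouwer's theorem gives a fixed point, and we must show that the retraction is not used if the truncation is deep enough. Write a point on an edge with null end $v$ as $\hat v'+hv$, where $\hat v'$ is the multiple of the other site with $\ip{\hat v'}v=-1$. The number $h$ measures depth in the cusp. Call a neighbor $q_f$ {\it low} if it is $p_0$ or is not a puncture on an edge at $v$, and put $h(q_f)=0$ in that case. Then $h(u)$ is at most a constant plus the average of the $h(q_f)$ with weights $-\ip{q_f}v$. The weights of the other neighbors are fixed, and those of low neighbors are bounded below. Here all constants are independent of the truncation.

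Every puncture on an edge at $v$ is joined by arcs to one with a low neighbor. Otherwise $P$ would contain a neighborhood of the 1-skeleton of a torus linking the cusp, and $P$ is planar. If $H$ is the maximum of $h$, induction on the number of arcs gives $H\le(1-\theta)H+\Theta$ for some $\theta,\Theta>0$. So $H$ is bounded independently of the truncation.
\end{proof}

\begin{lem}
\label{l:length}
The parts of $\bdy P$ in the hyperbolic pieces are homotopic to paths of total thick length $O(m/w^2)$. On a torus, length is measured in the boundary of the cusp.
\end{lem}

\begin{proof}
Cut $P\cap G$ along the faces. Give the resulting surfaces the straightened angles at punctures on non-degenerate edges, and right angles at all other vertices. For each boundary curve $\kappa$ of one of these surfaces, let $\delta(\kappa)$ be the sum of its exterior angles minus $2\pi$. By the combinatorial Gauss--Bonnet formula and Lemma \ref{l:saddle},
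\[\sum_\kappa\delta(\kappa)\le2\pi\,\iota(P\cap G),\]
with an error of at most $2\pi$ if $p_0$ lies in $G$. Summing over $G$ gives $O(m)$.

Let $\kappa$ have $k$ arcs in $\bdy Z$. Each contributes two right angles, so $\delta(\kappa)\ge(k-2)\pi$. By Lemma \ref{l:cells}, each is homotopic to a path of thick length $O(1/w)$. This accounts for the curves with $k\ge3$, and for the boundedly many curves through $p_0$ when $p_0\in A$.

Any other curve $\kappa$ straightens to a closed geodesic polygon, possibly with ideal vertices, whose exterior angles sum to at most $\delta(\kappa)+2\pi$. Triangulating this polygon by diagonals shows that $\delta(\kappa)$ is at least the area of the triangle on any three consecutive vertices. If the polygon collapses to an ideal point, then $\kappa$ has at least four right angles, so again $\delta(\kappa)\ge0$.

Let $\sigma$ be one of the $k\le2$ arcs of $\kappa$ in $\bdy Z$, and let $|\sigma|$ be its straightened length. Suppose first that $\sigma$ lies on a plane. If both its ends are ideal, they coincide, since otherwise $\kappa$ would visit three different planes. Then $\sigma$ has no thick length. If some end is not ideal, the adjacent side is perpendicular to the plane, and has length at least $cw$ by Lemmas \ref{l:w} and \ref{l:cells}. The right triangle on these two sides gives
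\[\delta(\kappa)\ge cw\min(1,|\sigma|).\]
If $\sigma$ lies on the horosphere of a site $v$, then the two adjacent sides run from $v$ to points outside $\{-\ip xv<\frac12\}$. The triangle they span gives the same inequality. In either case $\sigma$ is homotopic to a path of thick length at most $(C/w)\min(1,|\sigma|)\le C\delta(\kappa)/w^2$.
\end{proof}

In a window there is no metric to use. Instead we show that the two sides of the window see nearly the same curves.

\begin{lem}
\label{l:window}
The base of each window contains arcs cutting it into a disk such that, after an isotopy, $\bdy P$ meets their preimages and the boundaries of the windows in $\poly(\gamma(B))\,m$ points.
\end{lem}

\begin{proof}
Let $F$ be the base. Enlarge the window by a collar of its vertical boundary. By Lemma \ref{l:count}, each square in a neighboring piece that meets the window has two inessential arcs in $\Sigma$, with corresponding endpoints. Push these arcs, and everything they enclose, into the collar. The parts of $\bdy P$ that still leave the enlarged window belong to non-squares, so there are $O(m)$ of them.

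The squares in the prisms and the squares just pushed in project to disjoint arcs of $F$, both of whose lifts lie in $\bdy P$. There are $O(m)$ other arcs of $\bdy P$ over the hexagons and the collar. Each either crosses the collar or lies over a disk in the complement of the projected squares. Collapse each disk that is used in this way to a point. The projection of $\bdy P$ becomes a graph with $O(m)$ edges and closed curves, each covered at most twice. A spanning tree for the dual graph of a cellular extension gives $O(\gamma(B))$ arcs that cut $F$ into a disk, avoid the vertices, and each cross each edge at most twice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:short}]
Every annulus borders a rigid piece, and by Lemma \ref{l:count} only $O(m)$ arcs of $\bdy P$ in rigid pieces are essential. So $\bdy P$ meets $\bdy A$ in $O(m)$ points in minimal position. Passing to minimal position adds only paths in the cusps to the parts in hyperbolic pieces. It adds $O(\gamma(B))$ crossings with the arcs of Lemma \ref{l:window} for each bigon removed from the position given there.

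Passing to geodesic representatives increases thick length by at most a constant factor, plus a constant for each arc. To see this, project to the geodesic, and note that distinct horoballs are far apart and that each projects to within a bounded distance of its intersection with the geodesic, or to a bounded set.

All these quantities are sums over the components of $\bdy P$, and their total is $\poly(\gamma(B))\,m$. At least $m/2$ of the components are meridians, and these lie on $\Sigma$ or on toral cusps. One of them gives (b) or (c).
\end{proof}

\section{The triangulation: few tetrahedra implies small heights}

A {\it marking} of a torus is a basis of its first homology. A triangulated or flat torus is marked by a shortest basis. The {\it height} of a slope, or of an identification of marked tori, is the logarithm of the norm of the corresponding vector or matrix. Height is subadditive under composition.

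\begin{dfn}
A {\it system} is a 3-manifold $X$ with no sphere boundary components and with $\Sigma(X)$ triangulated, cut along tori into {\it parts} with marked boundary tori. The parts are of three kinds.
\begin{enumerate}
\item A {\it passive} part is a solid torus, $T^2\times I$, or the product of a pair of pants and a circle, with product markings.
\item A {\it raw} part is a triangulated manifold.
\item A {\it ready} part of {\it size} $N$ is a block whose surface $\Sigma$ has at most $N$ triangles, and whose hyperbolic pieces and windows are triangulated with at most $N$ tetrahedra. We require that a curve of $\Sigma$ lying in one of these pieces have length in $\Sigma$ at most $2^N$ times its length in the piece.
\end{enumerate}
Each torus of $\bdy X$ lies on a passive $T^2\times I$, and we attach one whenever a boundary torus is created. We say $X$ {\it embeds} if each of its components embeds in $S^3$.
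\end{dfn}

Let $h(X)$ be the number of passive parts plus the sum of the heights of the gluings. An {\it extension} of $X$ is obtained by gluing a triangulated manifold simplicially to each component of $\Sigma(X)$, so that only tori remain in the boundary. Let $e(X)$ be the least number of tetrahedra added in an extension that embeds.

\begin{dfn}
A system $X'$ is a {\it reduction} of $X$ with {\it overhead} $r$ if $X'$ embeds and the following hold.
\begin{enumerate}
\item $e(X)\le e(X')+r$.
\item If $\Sigma(X)=\emptyset$, then $X'$ has the same marked boundary as $X$, and $h(X')\le h(X)+r$. Moreover, any Dehn filling that makes each component of $X'$ into $S^3$ does the same for $X$.
\end{enumerate}
\end{dfn}

Reductions compose, and their overheads add. Note that heights matter only when $\Sigma(X)=\emptyset$. This section proves two propositions.

\begin{pro}
\label{p:decompose}
Let $X$ be a system that embeds, with a raw part $R$ of $N$ tetrahedra. There is a reduction with overhead $\poly(N)$ that replaces $R$ by passive parts and ready parts of size $\poly(N)$. It does not increase $V$ or $\gamma$, and it decreases $\gamma$ if $\Sigma(R)$ is compressible in $R$.
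\end{pro}

\begin{pro}
\label{p:compare}
Let $B$ be a ready part of size $N$.
\begin{enumerate}
\item If $\Sigma\ne\emptyset$, there is an adapted pants decomposition of length $2^{\poly(N)}$, whose curves in the hyperbolic pieces have geodesic length $2^{\poly(N)}$.
\item If $\Sigma=\emptyset$, then on each cusp the flat marking has height $\poly(N)$ relative to that of the triangulation. The meridian of the tube about any short geodesic has height $\poly(N)$ in the flat marking of the tube's boundary.
\end{enumerate}
\end{pro}

We begin with three lemmas needed for the first proposition.

\begin{lem}
\label{l:collar}
Suppose two triangulations of a closed surface $\Sigma$ have at most $N$ triangles, and some pants decomposition has length at most $2^N$ in both. Then they extend to a triangulation with $\poly(N)$ tetrahedra of the exterior of a link in $\Sigma\times I$. Hence exchanging one for the other changes $e(X)$ by $\poly(N)$.
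\end{lem}

\begin{proof}
Each triangulation has a pants decomposition of length $\poly(N)$ \cite{CHM}. These meet the given one in $2^{\poly(N)}$ points, so they are related by $\poly(N)$ elementary moves \cite{LY}. Drill out each decomposition in this sequence at its own level. The level pants cut the exterior into standard pieces and two end pieces, each needing $\poly(N)$ tetrahedra. The pieces are glued only along pairs of pants, so there is no twisting to account for.
\end{proof}

\begin{lem}
\label{l:cut}
Let $F$ be a normal surface of weight $W$ in a manifold $M$ with $N$ tetrahedra, consisting of $O(N)$ spheres, disks, annuli and tori. Then $M$ cut along $F$ has a triangulation with $O(N)$ tetrahedra in which the copies of $F$ are subcomplexes. Each boundary edge is a path through $\poly(N)W$ normal disks or triangles of $\bdy M$. If $F$ is closed, the triangulation of $\bdy M$ is unchanged.
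\end{lem}

\begin{proof}
This is the usual parallelity bundle argument; compare \cite{La3}. All but $O(N)$ of the pieces into which $F$ cuts the tetrahedra lie between parallel normal disks. These form an $I$-bundle. Its horizontal boundary is a subsurface of $F$, and its vertical boundary meets the remaining pieces in $O(N)$ rectangles. So its base has a triangulation with $O(N)$ triangles compatible with these rectangles. Choosing the edges along a spanning tree of the dual graph of its normal disks gives the bound on their lengths. Triangulate the resulting prisms and the remaining pieces by coning.
\end{proof}

\begin{lem}
\label{l:seifert}
A Seifert fibered space $S\subset S^3$ with non-empty boundary and $N$ tetrahedra is a union of $O(N)$ passive parts. The gluings, and the identifications with the markings of $\bdy S$, have height $\poly(N)$.
\end{lem}

\begin{proof}
By Cramer's rule, any slope or integer determined by linear algebra in the simplicial chain complex has height $\poly(N)$. This deals with solid tori and $T^2\times I$. Otherwise the base is planar, and $S$ contains an essential annulus of weight $2^{O(N)}$ \cite[\S6]{JT}, \cite{HLP}. This annulus is vertical, so it bounds the height of the fiber on one boundary torus. The fibers on the others are homologous to it.

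If $\bdy S$ is connected, then $S$ is a torus knot exterior, and the product of the orders of the exceptional fibers is the distance from the fiber to the null-homologous slope. Otherwise this product is the order of the torsion of $H_1(S,T)$, for any boundary torus $T$. Choose section curves of small height on $\bdy S$, and normalized invariants for the exceptional fibers. The one remaining integer invariant is determined by the rational homology class of the sum of the section curves. Now cut along vertical tori.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decompose}]
We apply Lemma \ref{l:cut} three times. First cut along normal spheres giving the prime decomposition of $R$, cap them off, and discard closed summands, which are 3-spheres. This expresses $X$ as a connected sum and does not change the boundary.

Next suppose a summand $R'$ has $\Sigma(R')$ compressible. It has a complete system of disjoint compressing disks that are vertex surfaces \cite[\S6]{JT}, and so have weight $2^{O(N)}$ \cite{HLP}. Cut along these. Then $R'$ is recovered from $\bdy$-irreducible manifolds by forming boundary connected sums and attaching 1-handles. Since $R'$ embeds, each of these 1-handles has both feet on one boundary component. Sliding the feet together turns it into a solid torus summand, and multiplies lengths by $\poly(N)$. By Lemma \ref{l:collar} we may therefore assume, with overhead $\poly(N)$, that $R'$ is a boundary connected sum of triangulated $\bdy$-irreducible manifolds and solid tori along subcomplexes.

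Replace $R'$ by these summands. Given extensions of the resulting systems that embed, glue the added manifolds together along the summing disks, using product collars on boundary tori. The result is an extension of the old system that is a connected sum of the new extensions. So it embeds, and this step is a reduction. It lowers $\gamma$.

Finally, in each irreducible and $\bdy$-irreducible summand, the JSJ tori and annuli can be taken normal with weight $2^{O(N^2)}$ \cite[\S2]{Mi}. Cut along them. If an annulus has no Seifert fibered side, thicken it to a solid torus and regard this as a Seifert piece. For each boundary torus of a Seifert piece that contains annuli, split off a product neighborhood as a binding. What is left of the Seifert pieces is made passive by Lemma \ref{l:seifert}. The other pieces form blocks, and these are ready of size $\poly(N)$ by Lemma \ref{l:cut}. That lemma also shows that the two markings of each JSJ torus have length $2^{\poly(N)}$ in its normal cell structure, so the gluing has height $\poly(N)$.
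\end{proof}

For Proposition \ref{p:compare}(1) we use real algebraic geometry, as Scull does in \cite{Scu}. Suppose a subset of $\mathbb R^n$ is defined by $\poly(n)$ equations and weak inequalities of bounded degree, with integer coefficients of at most $b$ bits. Then a ball about the origin of radius $\exp(b\,2^{\poly(n)})$ meets every component and contains every bounded component \cite{BR}.

\begin{proof}[Proof of Proposition \ref{p:compare}(1)]
Let $G$ be a hyperbolic piece. Use the edges of the doubled triangulation to generate $\pi_1\widehat G$. Consider the representations to $SL_2(\mathbb C)$ in which a chosen peripheral loop in each cusp has trace $\pm2$. Introducing variables for partial products, this is a set of the above kind with $n=\poly(N)$. By local rigidity, the conjugates of a lift of the holonomy form a component. So, after conjugation, each generator moves a base point by at most $2^{\poly(N)}$. Any pants decomposition of $\Sigma\cap G$ of length $2^{\poly(N)}$ in the triangulation of $G$ is therefore as required.

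Now consider a product window $F\times I$. Give $F$ a hyperbolic metric with systole at least $c$, in which the edge loops of $F\times\{1\}$ have length at most $b=2^{\poly(N)}$. These loops generate the fundamental group. So the representations of $\pi_1(F\times I)$ to $SL_2(\mathbb R)$ in which they have entries at most $2^{Cb}$ form a bounded set, and this set contains the holonomy. Hence the edge loops of $F\times\{0\}$ also have hyperbolic length $2^{\poly(N)}$. It follows that curves of length $2^{\poly(N)}$ on the two sides project to curves of $F$ with $2^{\poly(N)}$ intersections. For a twisted window, apply this to its product double cover.

In either case, take a family of curves of length $\poly(N)$ that fills the horizontal boundary. Its projection to the base has $2^{\poly(N)}$ crossings in minimal position. Choose a pants decomposition of the base that meets this projection $2^{\poly(N)}$ times. Its preimage meets the filling family $2^{\poly(N)}$ times, and so has length $2^{\poly(N)}$.
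\end{proof}

This argument is too weak for part (2), because parabolic subgroups are exponentially distorted. We use homology instead. Related bounds for tubes appear in work of White \cite{Wh} and Delzant--Potyagailo \cite{DP}.

\begin{proof}[Proof of Proposition \ref{p:compare}(2)]
Regard $B$ as a cusped manifold, with its core triangulated simplicially. Let $T$ be the boundary of the cusp or tube, and let $a,b$ be its flat marking. The torus $T$ has area $O(N)$ and injectivity radius at least $c$, so $a$ and $b$ have length $O(N)$.

Move the vertices to generic points, with the boundary vertices far out in the cusps, and straighten the simplices projectively. Extending over the ends gives a proper map $f\colon B\to B$ that is homotopic to the identity, keeps the ends deep in the cusps, and is the identity far out.

Let $\Gamma$ be a copy of $a\cup b$ on a torus near $T$, and let $a'$ and $b'$ be copies of $a$ and $b$ slightly further into the cusp or tube. Make them geodesic polygons with $\poly(N)$ sides. Each straight triangle has area less than $\pi$, and each straight tetrahedron has volume at most $v_3$. Averaging over translations of the torus and over levels in a shell of width one, we can arrange that the preimages of $\Gamma$, $a'$ and $b'$ consist of $\poly(N)$ segments. They are then subcomplexes of a subdivision with $\poly(N)$ simplices.

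Put $U=B-\Gamma$ and $U'=f^{-1}(U)$. The map $U'\to U$ is proper of degree one. So taking preimages gives an injection $H_1(U;\mathbb Q)\to H_1(U';\mathbb Q)$, with left inverse $f_*$.

For a tube, the meridian $xa'+yb'$ is null-homologous in $U$. The core has infinite order in $H_1(U)$, since it links the meridian cycle in $\Gamma$ once. So $(x,y)$ is the unique primitive rational relation between the classes of $f^{-1}(a')$ and $f^{-1}(b')$ in $U'$.

For a cusp, the homology of the end injects into $H_1(U;\mathbb Q)$, as one sees by intersecting with the vertical annuli from $\Gamma$ to infinity. So $a$ and $b$ are the unique classes on the boundary torus of the triangulation that are rationally homologous in $U'$ to $f^{-1}(a')$ and $f^{-1}(b')$. In both cases Cramer's rule gives height $\poly(N)$.
\end{proof}

\section{The induction: short meridians imply a small link exterior}

\begin{pro}
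\label{p:induction}
Suppose a system embeds, and consists of a raw part with $t$ tetrahedra and products on its boundary tori. Then it has a reduction with overhead $\poly(t)$ in which every part is passive.
\end{pro}

The next lemma is the inductive step. Its essential feature is that the size of the new parts does not depend on the size of the old one. For a system $X$ with no raw parts, let $a(X)$ be the sum of $a(B)$ over the ready parts.

\begin{lem}
\label{l:step}
Let $X$ be a system that embeds and has no raw parts, with $V(X)\le V_*$ and $\gamma(X)\le\gamma_*$. Let $B$ be a ready part of size $N$, let $\epsilon\le c/(V_*+\gamma_*+1)$, and put $\eta=C\epsilon V_*$. There is a reduction $X'$, with overhead $\poly(N,1/\epsilon)$ and $\gamma(X')\le\gamma(X)$, that replaces $B$ by passive parts and ready parts of size $\poly(1/\epsilon)$. For some $L=\poly(\gamma_*)$, one of the following holds.
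\begin{enumerate}
\item $\gamma(X')<\gamma(X)$ and $V(X')\le V(X)+L+\eta$.
\item $V(X')\le V(X)-1/L+\eta$.
\item $a(X')<a(X)$ and $V(X')\le V(X)+\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
By Fox's theorem \cite{Fo}, the component of $X$ containing $B$ embeds with complement a union of handlebodies. Apply Proposition \ref{p:short} to $B$. If $\Sigma\ne\emptyset$, let $\PP$ be given by Proposition \ref{p:compare}.

In case (c) we first change the embedding. Two systems of $O(\gamma_*)$ disjoint curves or arcs in a surface can be made to cross $\poly(\gamma_*)$ times, by applying to one of them a homeomorphism that fixes the boundary \cite{MSTW2}. Such homeomorphisms of the bases of the windows extend over $X$. So we may assume that the arcs in (c) meet $\PP$ in $\poly(\gamma_*)$ points.

\medskip
{\it A new triangulation.} Let $B^\circ$ be obtained by removing the tubes about all geodesics of length less than $\epsilon$. By Lemma \ref{l:w} these tubes miss $\Sigma$. There are $O(V_*)$ of them, so the term $C\ell$ in Lemma \ref{l:volume} is at most $\eta$. The tubes become passive parts.

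Truncate the cusps of the hyperbolic pieces. After rescaling by $1/\epsilon$, what remains of these pieces has uniformly bounded geometry and volume $O(V_*/\epsilon^3)$. So it has a triangulation with $O(V_*/\epsilon^3)$ tetrahedra that are uniformly bilipschitz to regular ones. This is the construction of J{\o}rgensen and Thurston; see \cite{KR, CMS}. Triangulate the windows so that $\PP$, and in case (c) the arcs, have length $\poly(\gamma_*)$ there. Extend over the bindings. This triangulates $B^\circ$ with $\poly(1/\epsilon)$ tetrahedra.

Simple closed geodesics stay out of the cusps, so $\PP$ has length $2^{\poly(N,1/\epsilon)}$ in both the old and new triangulations of $\Sigma$. By Lemma \ref{l:collar}, the change of triangulation has overhead $\poly(N,1/\epsilon)$. When $\Sigma=\emptyset$, the same follows from Proposition \ref{p:compare}(2).

We may alter the new triangulation by twisting along annuli that run across a binding from its boundary torus to $\Sigma$. These twists preserve $\PP$. In case (a), use them to give the meridian $s$ of the removable binding length $\poly(1/\epsilon)$. This is possible since the slopes meeting the fiber $q\le2$ times form a single orbit for each $q$. In case (c), all strands of the simple curve $\alpha$ that cross a given annulus of $\Sigma$ in a binding twist by the same amount, up to a bounded error. Removing this twisting gives $\alpha$ length $\poly(1/\epsilon)$. In case (b), the meridian $s$ already has length $\poly(1/\epsilon)$.

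\medskip
{\it Attaching a handle or a solid torus.} In case (c), replace $B^\circ$ by the raw part $B^\circ[\alpha]$. The new system embeds, and an extension of it, together with the triangulated handle, is an extension of the old one.

In cases (a) and (b), the slope $s$ is the meridian of a solid torus $W$ in the complement of $B$. Detach $X\cap W$ from $B^\circ$, and replace $B^\circ$ by the raw part $B^\circ(s)$. To the exposed torus of $X\cap W$ glue a trefoil exterior, made of passive parts, with its meridian along $s$. Both new components embed. Conversely, in any embedding of a trefoil exterior in $S^3$, the complement is a solid torus whose meridian is that of the trefoil. So any embedded extension or $S^3$ filling of the second component fits into the filling solid torus of the first. This is therefore a reduction. When $\Sigma=\emptyset$, the trefoil's gluing has height at most that of the old gluing plus $\poly(N,1/\epsilon)$.

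In every case the raw part has $\poly(1/\epsilon)$ tetrahedra. Apply Proposition \ref{p:decompose} to it to obtain $X'$.

\medskip
{\it The outcome.} In case (c), $\gamma$ decreases. Extend the curves of $\PP$ in the windows to a geometric pants decomposition. By the collar lemma, $\alpha$ meets it $2^{\poly(\gamma_*)}$ times. So Lemma \ref{l:volume}(3) gives (1). In case (b), Lemma \ref{l:volume}(2) gives (2).

In case (a), $V$ increases by at most $\eta$. If $q=0$, then the fiber bounds a disk. If $kq=1$ and the annulus borders a window, then the window acquires a free vertical annulus, and the product of an essential arc with $I$ compresses $\Sigma$. In both situations (1) holds. If $kq=2$, the filled binding merges with the adjacent windows and no other piece changes, so (3) holds.

Finally, suppose $kq=1$ and the annulus borders a hyperbolic piece $G$. The double of the drilled piece is hyperbolic, and the filling amounts to a Dehn filling of one of its cusps. If the result is not hyperbolic, the last claim of Lemma \ref{l:volume} gives (2). If it is hyperbolic, then the reflection is realized by an isometry. So the union of the drilled piece and the filled binding is a hyperbolic piece, and (3) holds.
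\end{proof}

\begin{proof}[Proof of Proposition \ref{p:induction}]
Apply Proposition \ref{p:decompose}, and then apply Lemma \ref{l:step} for as long as a ready part remains. Let $\gamma_*$ and $V_0$ be the initial values of $\gamma$ and $V$, both $O(t)$. Put $V_*=V_0+\gamma_*(L+1)+1$, and fix $\epsilon=1/\poly(t)$ so small that $(\frac32\gamma_*+1)\eta\le1/(2L)$.

There are at most $\gamma_*$ steps of type (1), and at most $\frac32\gamma_*$ consecutive steps of type (3). Group each run of type (3) with the step that follows it. A group ending in type (1) raises $V$ by at most $L+1$. A group ending in type (2) lowers $V$ by at least $1/(2L)$. So $V$ never exceeds $V_*$, and the process stops after $\poly(t)$ steps. All ready parts have size $\poly(t)$, so each step has overhead $\poly(t)$.
\end{proof}

It remains to bound the filling slopes of a passive system. We use a theorem of Lohrey \cite{Lo} on equations $g_0u_1^{n_1}g_1\cdots u_k^{n_k}g_k=1$ in a fixed hyperbolic group. The solutions in $\mathbb N^k$ form a finite union of sets $b+\mathbb Np_1+\dots+\mathbb Np_d$, in which all entries of $b$ and the $p_i$ are polynomially bounded in the total word length of the equation.

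\begin{lem}
\label{l:graph}
If a system $X$ embeds and has only passive parts, then each component has an $S^3$ filling along slopes of height $\poly(h(X))$.
\end{lem}

\begin{proof}
Assume $X$ is connected, and fix an $S^3$ filling. Regard the filling solid tori as parts whose meridians are unknowns. We will simplify the system while recording equations. We allow a part $T^2\times I$ to carry a power $U^n$ of a Dehn twist, with $n$ an integer unknown. The identification across a chain of such parts is then a word in constant matrices and powers of $U$.

While a part $Q=(\text{pants})\times S^1$ remains, some solid torus is joined by a chain to such a part, with its meridian at distance at most one from the fiber. Otherwise the fundamental group would be non-trivial. If the distance is one, record that the meridian is the image of a section curve under $U^n$, for a new unknown $n$. Replace $Q$, the chain and the solid torus by a product carrying the corresponding twist. If the distance is zero, record that the meridian is the fiber. Replace the same parts by two solid tori whose meridians are fibers; this undoes a connected sum. In the end each component is a pair of solid tori joined by a chain, and we record that their meridians have distance one.

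Any solution of these equations gives an $S^3$ filling of $X$. Each solid torus and each chain enters only one equation. An equation involving an unknown meridian can therefore be set aside, and solved for that meridian at the end. If it involves two, give one of them a standard value. Every other equation says that a word takes one known slope to another. After adding an unknown for the stabilizer of a slope and fixing signs, it is an equation of Lohrey's form in $GL_2(\mathbb Z)$.

Put $h=h(X)$. There are $O(h)$ equations and unknowns, and their total word length is $2^{O(h)}$. For each equation choose a linear set containing our given solution. Requiring that shared unknowns agree gives a solvable integer program with $O(h)$ rows and entries $2^{O(h)}$. It has a solution with entries $2^{\poly(h)}$ \cite{Pa}. The unknown meridians then have height $\poly(h)$.
\end{proof}

Theorem \ref{t:small} now follows. Cone off any sphere boundary components of $X$, and apply Proposition \ref{p:induction} to obtain a passive system $X'$. Since $e(X')=0$, we get (1). If $\bdy X$ is a union of tori, then $h(X')=\poly(t)$, and Lemma \ref{l:graph} gives (2).

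\section{The certificate: small slopes imply membership in NP}

A slope with polynomially many digits may need exponentially many tetrahedra to fill, so we cannot yet appeal to 3-sphere recognition. We avoid writing the fillings down by crushing them, adapting the method of \cite{JR, Sc}.

\begin{pro}
\label{p:np}
Deciding whether a triangulated 3-manifold $Y$, whose boundary consists of spheres and tori, embeds in $S^3$ is in NP.
\end{pro}

Crushing a normal sphere or disk deletes each tetrahedron that contains a quadrilateral. It reglues the remaining faces by tracing through the deleted tetrahedra, in each of which the quadrilateral type pairs off the four faces. The effect on the manifold is a sequence of the following operations \cite{JR, Bu}: undoing a connected sum, cutting along a disk, filling a boundary sphere, and deleting a component that is $B^3$, $S^3$, $\mathbb RP^3$, $L(3,1)$ or $S^2\times S^1$.

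Call $Y$ {\it admissible} if $H_1(\bdy Y)\to H_1(Y)$ is onto. This can be checked in polynomial time, and holds whenever $Y$ embeds. An admissible manifold has no closed summand with non-trivial first homology. So crushing changes its prime summands only by balls, 3-spheres and solid tori. Thus an admissible manifold embeds if and only if the crushed manifold does.

If a triangulation with $N$ tetrahedra has a normal sphere or disk that is not a vertex link, then it has a fundamental one, of weight $2^{O(N)}$, provided the manifold embeds. Crushing it lowers $N$. When there is no such surface the triangulation is {\it 0-efficient}. A 0-efficient component with boundary, other than a ball, is irreducible and $\bdy$-irreducible, contains no normal sphere, and has one vertex in each boundary torus \cite[\S5]{JR}.

\begin{lem}
\label{l:smallplanar}
Let $Y$ be connected and 0-efficient, with $N$ tetrahedra and boundary a non-empty union of tori, and suppose $Y$ embeds. Then there is a connected surface $F$ of weight $2^{\poly(N)}$, normal except possibly for one octagon, with the following property. Filling a non-empty set of the tori met by $F$, along the slopes of $\bdy F$, gives a manifold that embeds and in which $F$ caps off to a sphere or a disk.
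\end{lem}

\begin{proof}
Embed $Y$ as a link exterior with meridians $s_i$ of length $2^{\poly(N)}$, using Theorem \ref{t:small}. Take Li's planar surface $P$, as in Lemma \ref{l:planar}. If $P$ is essential it can be made normal. Otherwise all of its boundary curves are meridians, and it can be made almost normal by the main theorem of \cite{BDTS}. If its exceptional piece is an annulus, compress it and keep a component with boundary. So $P$ has at most one octagon, and is otherwise normal.

Consider the surfaces that use only the disk types of $P$, and whose boundary has slope $s_i$ on each torus where that of $P$ does. Each boundary torus has two triangles, and $\bdy P$ omits one of the three arc types there. So these surfaces have no trivial boundary curves, and the slope conditions are linear equations with coefficients $2^{\poly(N)}$. On this cone, the Euler characteristic after capping off the meridians is linear, and it is positive on $P$. So it is positive on some fundamental summand $F$ of $P$, which has weight $2^{\poly(N)}$.

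As $S^3$ contains no projective plane, $F$ caps off to a sphere or a disk. It remains to see that $\bdy F$ contains a meridian. If not, then $F$ is a sphere or a disk in $Y$. By 0-efficiency it contains the octagon, so $P$ is meridional and $F$ is closed. Normalizing $F$ toward the side containing $\bdy Y$ would then give a normal sphere, a contradiction.
\end{proof}

If $F$ has an octagon, subdivide the interior of that tetrahedron in a fixed way so that the octagon and the vertex-linking triangles become normal. This adds a bounded number of tetrahedra; compare \cite{BT}. Now make the fillings of Lemma \ref{l:smallplanar} with layered solid tori, and cap off $F$ with normal meridian disks to get $\widehat F$.

\begin{lem}
\label{l:crush}
If $k$ tori are filled, then the result of crushing $\widehat F$ has $N+O(k)$ tetrahedra. It can be computed from $Y$ and $F$ in time $\poly(N)$.
\end{lem}

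\begin{proof}
Apart from at most three initial tetrahedra, each layered solid torus is built by layerings that increase the weight of the meridian \cite{JS}. Such a layering replaces an edge of weight $p-q>0$ by one of weight $p+q$, where $p$ and $q$ are the weights of the other two edges. The meridian disk meets the new tetrahedron in triangles and $p-q$ quadrilaterals, and these quadrilaterals cross both the old edge and the new one. So the tetrahedron is deleted, and each of its outer faces is paired with an inner face.

The layers fall into $\poly(N)$ runs, one for each term in the continued fraction of the slope. Tracing through a run amounts to raising a fixed permutation of the corners of two triangles to a power given in binary. This takes polynomial time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:np}]
The certificate is a sequence of operations of three kinds.
\begin{enumerate}
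\item Crush a normal sphere or disk that is not a vertex link.
\item Subdivide, fill and crush as in Lemma \ref{l:crush}.
\item Delete a component that is a 3-sphere or a ball, using the certificate of \cite{Sc}.
\end{enumerate}
Surfaces and slopes are given in binary. The verifier checks that each surface is connected, using \cite{AHT}, and computes its Euler characteristic. It also checks that each manifold being crushed is admissible, which for a filled manifold is linear algebra with the slopes. It accepts if nothing remains at the end.

If the verifier accepts, then $Y$ embeds, by backward induction. Conversely, suppose $Y$ embeds. Use operations (1) and (3) until every component is 0-efficient with torus boundary, then use operation (2), and repeat. Operation (1) lowers the number of tetrahedra. Operation (2) fills $k\ge1$ boundary tori and adds $O(k)$ tetrahedra, and no operation creates a boundary torus. So all the triangulations have linear size, and the certificate has polynomial size.
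\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For a manifold $X$, the certificate consists of a triangulated $Y\supset X$ as in Theorem \ref{t:small}(1), together with a certificate that $Y$ embeds.

Suppose a complex $\mathcal K$ embeds in $\mathbb R^3$. A regular neighborhood of $\mathcal K$ has one handle for each simplex. So it has a triangulation of polynomial size that contains a subdivision of $\mathcal K$ as a proper subcomplex. The certificate consists of this triangulation and subdivision, together with a certificate that the neighborhood embeds in $S^3$. Any such data show that $\mathcal K$ embeds in $S^3$ and misses a point. Hence all three problems are in NP. They are NP-hard by \cite{dMRST}.
\end{proof}

\end{document}
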